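\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\sdepth}{\operatorname{sdepth}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\rH}{\widetilde{H}}

\begin{document}

\title{Partitioning Minimal Cohen-Macaulay Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

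\begin{abstract}
By a theorem of Dao, Doolittle and Lyle, a Cohen-Macaulay complex is the disjoint union of Boolean intervals and a minimal Cohen-Macaulay subcomplex. We prove that this subcomplex also splits into intervals if its dimension is at most two, and in every dimension after two barycentric subdivisions. In particular, every two-dimensional Cohen-Macaulay complex is partitionable, which settles the last open dimension of Stanley's partitionability conjecture. We also show that Garsia's conjecture on Cohen-Macaulay posets holds after one subdivision, and that Stanley's depth inequality holds for quotients of squarefree monomial ideals of depth at most three.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about what is left of a Cohen-Macaulay complex when no further facet can be removed from it. We work over a field $k$ and abbreviate Cohen-Macaulay to CM. Following Dao, Doolittle and Lyle \cite{DDL}, a CM complex is called minimal CM if deleting any one facet from its facet list destroys the CM property. Their main theorem \cite[Theorem 1.1]{DDL} says that every CM complex $\Delta$ is shelled over a minimal CM complex $\Gamma$. Each shelling move adds a Boolean interval topped by a facet, so the theorem gives a decomposition
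\begin{equation}\label{eq:ddl}
\Delta=\Gamma\sqcup[R_1,F_1]\sqcup\dots\sqcup[R_m,F_m].
\end{equation}
It does not decompose $\Gamma$, which may be all of $\Delta$, even after any number of barycentric subdivisions. We strengthen the theorem by breaking up $\Gamma$ as well. Recall that a complex is partitionable if it is a disjoint union of intervals topped by facets, and write $\sd$ for barycentric subdivision.

\begin{theorem}\label{t1}
Every CM complex $\Delta$ is shelled over a minimal CM complex $\Gamma$ such that the $2$-skeleton of $\Gamma$ and the complex $\sd^2\Gamma$ are partitionable. In fact, every $\Gamma$ in \eqref{eq:ddl} has these properties, and the following hold.
\begin{enumerate}
\item[$(1)$] If $\dim\Delta\le 2$, then the intervals in \eqref{eq:ddl} extend to a partitioning of $\Delta$. $($Corollary \ref{cor:two}$)$
\item[$(2)$] In every dimension, $\sd^2\Delta$ has a partitioning that refines the subdivision of \eqref{eq:ddl}. $($Corollary \ref{cor:sd2}$)$
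\end{enumerate}
\end{theorem}

Stanley conjectured that all CM complexes are partitionable, and Garsia \cite[Remark 5.2]{Ga} proposed the same for order complexes of CM posets. Duval, Goeckner, Klivans and Martin \cite{DGKM} found a counterexample to Stanley's conjecture in dimension three, so the bound in (1) cannot be raised. They pointed out that dimension two was undecided, and Woodroofe still lists it as open in \cite[Section 6]{Wo}. The closest positive result is due to Santamar\'ia-Galvis \cite{SG}, who partitioned all triangulations of the projective plane and of the dunce hat. These are two of the families of minimal CM complexes in \cite{DDL}.

As for subdivisions, Juhnke-Kubitzke and Venturello \cite[Remark 3.11]{JV} ask whether $\sd\Delta$ is partitionable for every CM complex $\Delta$. We know of no earlier proof that every CM complex has any partitionable subdivision. Hachimori \cite{Ha} showed that shellable or constructible subdivisions need not exist. Decompositions into pieces more general than intervals were known, namely the Boolean trees of Duval and Zhang \cite{DZ} and Welschinger's Morse tilings of $\sd^2\Delta$ \cite{We}.

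Theorem \ref{t1} is deduced from the following more general statements.

\begin{theorem}\label{t2}
\
\begin{enumerate}
\item[$(1)$] Every CM complex of dimension at most two, absolute or relative, is partitionable. $($Theorem \ref{thm:low}$)$
\item[$(2)$] If $I'\subsetneq I$ are squarefree monomial ideals, then $\sdepth I/I'\ge\min\{3,\depth I/I'\}$. $($Corollary \ref{cor:sdepth}$)$
\item[$(3)$] The barycentric subdivision of the order complex of a CM poset is partitionable. $($Theorem \ref{thm:poset}$)$
\end{enumerate}
\end{theorem}

We do not settle Garsia's conjecture, or the question of Juhnke-Kubitzke and Venturello, in dimensions three and higher.

Section \ref{sec2} fixes notation and records a standard visibility argument. Section \ref{sec3} treats dimension two by means of a trace computation. Section \ref{sec4}, which is independent of Section \ref{sec3}, builds partitionings of subdivisions. Section \ref{sec5} gives examples and discusses sharpness.

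\section{Background and Notation}\label{sec2}

All complexes and posets are finite. Homology has coefficients in $k$ unless another field is shown. The void complex has no faces, and differs from $\{\varnothing\}$. We regard it as minimal CM, so that a shellable complex has a decomposition \eqref{eq:ddl} with $\Gamma$ void. The link $\lk_\Sigma\sigma$ is void when $\sigma\notin\Sigma$.

\begin{defn}
A \textbf{$d$-interval} is a family $[R,F]=\{\sigma : R\subseteq\sigma\subseteq F\}$ with $R\subseteq F$ and $|F|=d$. It is \textbf{proper} if $\varnothing\ne R\ne F$. A family of sets is \textbf{$d$-partitionable} if it is a disjoint union of $d$-intervals.
\end{defn}

So a pure complex of dimension $d-1$ is partitionable exactly when it is $d$-partitionable.

A relative complex is a pair $(\Delta,\Sigma)$, where $\Sigma$ is a possibly void subcomplex of $\Delta$. Its faces are the members of $\Delta\setminus\Sigma$. Its depth is the depth of the quotient $I_\Sigma/I_\Delta$ of Stanley-Reisner ideals, and it is CM if this module is. We use the relative form of the criterion of Hochster and Reisner; see \cite[Section III.7]{St96} and \cite[Section 1]{AS}.

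\begin{prop}\label{prop:depth}
The pair $(\Delta,\Sigma)$ has depth at least $\ell$ if and only if
\begin{equation}\label{eq:depth}
\rH_i(\lk_\Delta\sigma,\lk_\Sigma\sigma)=0\quad\text{for all }\sigma\in\Delta\text{ and all }i<\ell-1-|\sigma|.
\end{equation}
\end{prop}

In particular, links in a CM complex are CM. We also use that CM complexes are pure, and that the CM property depends only on the underlying topological space \cite{Mu}.

A \textbf{flag} is a possibly empty collection of sets that is totally ordered by inclusion. For a family of sets $\Phi$, let $\sd\Phi$ be the family of flags of nonempty sets whose union belongs to $\Phi$. For a complex this is the usual barycentric subdivision. The operation $\sd$ respects disjoint unions.

The next lemma is the known method of partitioning a convex triangulation by looking at it from a generic point; see \cite[Proposition III.2.8]{St96}, and \cite{KV} for the half-open version. We prove the form we need.

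\begin{lemma}\label{lem:visible}
Let $K=\{p : \ell_j(p)\ge0\text{ for all }j\in L\}$ be a pointed, full-dimensional polyhedral cone in a real vector space of dimension $d$, where the $\ell_j$ are nonzero linear forms. Let $T$ be a simplicial complex whose vertices are vectors and whose faces span the cones of a triangulation of $K$. Let $N\subseteq L$, and suppose some vector $q$ has $\ell_j(q)<0$ for $j\in N$ and $\ell_j(q)>0$ for $j\notin N$. Then
\[
T_N=\{\sigma\in T : \text{no }\ell_j\text{ with }j\in N\text{ vanishes on all of }\sigma\}
\]
is $d$-partitionable. If $\varnothing\ne N\ne L$, the intervals can be taken to be proper.
\end{lemma}

\begin{proof}
Each facet $M$ of $T$ is a basis. Perturb $q$ so that its coordinates in all of these bases are nonzero, and let $R_M\subseteq M$ be the set where they are negative. Fix $\sigma\in T$, let $p$ be the sum of its vertices, and let $\varepsilon>0$ be sufficiently small. Then $p+\varepsilon q\in K$ if and only if $\sigma\in T_N$.

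If $p+\varepsilon q$ lies in the cone of $M$, then so does $p$, and hence $\sigma\subseteq M$. Reading off coordinates, we see that $p+\varepsilon q$ lies in the cone of $M$ if and only if $R_M\subseteq\sigma\subseteq M$, and that it is then an interior point of that cone. The cones cover $K$ and have disjoint interiors, so $T_N=\bigsqcup_M[R_M,M]$. Finally, $R_M=\varnothing$ forces $q\in K$ and so $N=\varnothing$, while $R_M=M$ forces $-q\in K$ and so $N=L$.
\end{proof}

\begin{cor}\label{cor:product}
\
\begin{enumerate}
\item[$(1)$] If $\Phi$ is $d$-partitionable, then so is $\sd\Phi$.
\item[$(2)$] Let $F$ and $F'$ be nonempty totally ordered sets, and suppose at least one of the intervals $[R,F]$ and $[R',F']$ is proper. Then the chains in the product poset $F\times F'$ whose two projections contain $R$ and $R'$, respectively, form a disjoint union of proper $(|F|+|F'|-1)$-intervals.
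\end{enumerate}
\end{cor}

\begin{proof}
For (1) we may assume $\Phi=[R,F]$. Apply Lemma \ref{lem:visible} to the barycentric subdivision of the nonnegative orthant of $\RR^F$, with the coordinates as the linear forms and with $N=R$.

For (2), work in the space of pairs $(x,y)\in\RR^F\times\RR^{F'}$ with $\sum x_i=\sum y_j$, and let $K$ be the cone where all coordinates are nonnegative. It is the cone over a product of two simplices. Sending $(i,j)$ to $(e_i,e_j)$ identifies the chains of $F\times F'$ with the faces of the staircase triangulation of that product \cite[Section 6.2]{DRS}. Take $N=R\sqcup R'$. To find $q$, suppose for instance that $[R',F']$ is proper, and choose any $x$ with the required signs. Both signs are required among the coordinates of $y$, so we can arrange that $\sum y_j=\sum x_i$.
\end{proof}

\section{Main Results in Dimension Two}\label{sec3}

We cover the vertices one at a time, each by an interval $[\{v\},F]$. The edge of $F$ opposite $v$ need not have been covered yet, so these steps are more general than shelling moves. The key lemma says that one of them always preserves the vanishing of first homology. Its proof needs characteristic zero.

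\begin{lemma}\label{lem:trace}
Let $\dim\Delta\le2$, and let $\Sigma$ be a nonvoid subcomplex with vertex set $W$ such that $H_1(\Delta,\Sigma;\QQ)=0$. Suppose some triangle of $\Delta$ has exactly two vertices in $W$. Then there is a triangle $F\in\Delta$ with $F\setminus W=\{v\}$ for some vertex $v$, such that
\[
H_1(\Delta',\Sigma';\QQ)=0.
\]
Here $\Delta'=\Delta\setminus\{F\}$, and $\Sigma'$ is obtained from $\Sigma$ by adding $v$ and the two edges of $F$ that contain $v$.
\end{lemma}

\begin{proof}
Let $(C_\bullet,\partial)$ be the rational chain complex of $(\Delta,\Sigma)$. In this proof $uv=-vu$ denotes an oriented edge. Let $Z\subseteq C_1$ be the space of cycles. By hypothesis there is a set $B$ of oriented triangles of $\Delta\setminus\Sigma$ whose boundaries form a basis of $Z$. Let $(\lambda_F)_{F\in B}$ be the dual basis, and put $B_j=\{F\in B : |F\setminus W|=j\}$.

Let $E\subseteq C_1$ be spanned by the edges of $\Delta\setminus\Sigma$ with both ends in $W$, and let $\pi\colon C_1\to E$ be the coordinate projection. These edges are relative cycles, so $E\subseteq Z$. Thus $\pi$ restricts to an idempotent endomorphism of $Z$, whose trace is $\dim E$.

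We compute the same trace in the basis $(\partial F)_{F\in B}$. We have $\pi\partial F=\partial F$ for $F\in B_0$, and $\pi\partial F=0$ for $F\in B_2\cup B_3$. For $F\in B_1$, write $\partial F=av+vb+ba$ with $v\notin W$, and put $c_F=av+vb$. Then $c_F\in Z$ and $\pi\partial F=\partial F-c_F$. Therefore
\begin{equation}\label{eq:trace}
\dim E=|B_0|+|B_1|-\sum_{F\in B_1}\lambda_F(c_F).
\end{equation}

We claim that $|B_0|+|B_1|>\dim E$. Choose a triangle $\{x,y,z\}\in\Delta$, not necessarily in $B$, with $x,y\in W$ and $z\notin W$. Define $\alpha\colon C_1\to\QQ$ by setting $\alpha(xu)=1$ for each edge $xu$ with $u\notin W$, and $\alpha=0$ on all other edges. The map
\[
(\pi,\alpha)\colon Z\longrightarrow E\oplus\QQ
\]
is onto, since it sends $e\in E$ to $(e,0)$ and sends $xz+zy$ to $(0,1)$. It kills $\partial F$ for every $F\in B_2\cup B_3$. Indeed, this is clear if $x\notin F$, and otherwise $\partial F=xu+uu'+u'x$ with $u,u'\notin W$, so that $\alpha(\partial F)=1+0-1=0$. Hence the images of the $\partial F$ with $F\in B_0\cup B_1$ span $E\oplus\QQ$, which proves the claim.

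By \eqref{eq:trace}, some $F\in B_1$ has $\lambda_F(c_F)\ne0$. Fix this $F$ and write $c_F=av+vb$ as above. Then $c_F$, together with the $\partial G$ for $G\in B\setminus\{F\}$, is again a basis of $Z$.

Let $\zeta$ be a $1$-cycle of $(\Delta',\Sigma')$, viewed as an element of $C_1$ that involves neither $av$ nor $vb$. Its boundary in $C_0$ is $tv$ for some $t\in\QQ$. So $\zeta-t\,av\in Z$, and we may write
\[
\zeta-t\,av=s\,c_F+\sum_{G\in B\setminus\{F\}}s_G\,\partial G .
\]
The edges $av$ and $vb$ are zero in the chain complex of $(\Delta',\Sigma')$. Thus $\zeta$ is a boundary there.
\end{proof}

\begin{theorem}\label{thm:low}
Let $1\le\ell\le3$, and suppose $(\Delta,\Sigma)$ has depth at least $\ell$ over some field. Then the family of faces of $\Delta\setminus\Sigma$ with at most $\ell$ vertices is $\ell$-partitionable. In particular, every absolute or relative CM complex of dimension at most two is partitionable.
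\end{theorem}

\begin{proof}
We begin with some reductions. The rank of an integer matrix over $\QQ$ is at least its rank over any other field, so \eqref{eq:depth} holds over $\QQ$. Discarding the faces with more than $\ell$ vertices does not change the groups in \eqref{eq:depth}, so we may assume $\dim\Delta\le\ell-1$.

If $\ell<3$, cone both $\Delta$ and $\Sigma$ with a new vertex $p$, where the cone over the void complex is void. The new pair satisfies \eqref{eq:depth} for $\ell+1$. Indeed, the links of a face containing $p$ are links in the old pair, and the links of any other face are cones or void. In an $(\ell+1)$-partitioning of the new pair, the top of each interval contains $p$. Keeping only the faces that contain $p$, and deleting $p$ from them, gives an $\ell$-partitioning of the old pair. So we may assume $\ell=3$.

Suppose $\Sigma$ is void and $\Delta$ is not. A facet $F_0$ of $\Delta$ has link $\{\varnothing\}$, so it is a triangle by \eqref{eq:depth}. Use the interval $[\varnothing,F_0]$, and replace $\Sigma$ by this simplex. Condition \eqref{eq:depth} survives, because it is vacuous for $\sigma=F_0$, and for any other $\sigma$ the new $\lk_\Sigma\sigma$ is void or acyclic. So we may assume $\Sigma$ is nonvoid.

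Let $W_0$ be the vertex set of $\Sigma$. Applying \eqref{eq:depth} to the empty face and to the vertices, we obtain the following.
\begin{enumerate}
\item[(a)] $H_1(\Delta,\Sigma;\QQ)=0$, and every component of $\Delta$ meets $W_0$.
\item[(b)] If $a\in W_0$, then every component of $\lk_\Delta a$ meets $W_0$.
\item[(c)] If $a$ is a vertex outside $W_0$, then $\lk_\Delta a$ is connected.
\end{enumerate}

Starting from $(\Delta,\Sigma)$, apply Lemma \ref{lem:trace} for as long as possible. Each application removes exactly one $3$-interval $[\{v\},F]$ from the faces of the relative complex, and adds $v$ to the subcomplex. Let $(\Delta^*,\Sigma^*)$ be the final pair, and let $W$ be the vertex set of $\Sigma^*$. All deleted triangles lie inside $W$. Since the process has stopped, no triangle of the original complex $\Delta$ has exactly two vertices in $W$. Note also that each vertex of $W\setminus W_0$ has a neighbor in $W$.

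We claim that $W$ contains all vertices of $\Delta$. If not, then by (a) there is an edge $\{a,v\}$ with $a\in W$ and $v\notin W$. The component of $v$ in $\lk_\Delta a$ meets $W$. This follows from (b) if $a\in W_0$, and otherwise from (c), since $a$ has a neighbor in $W$. Hence $\lk_\Delta a$ has an edge with exactly one end in $W$. Together with $a$ it forms a triangle with exactly two vertices in $W$, a contradiction.

Thus $\Delta^*\setminus\Sigma^*$ consists of edges and triangles only. Since $H_1(\Delta^*,\Sigma^*;\QQ)=0$, the boundary map from its triangles to its edges is onto. So its matrix has a nonzero minor that uses all the edges. A nonzero term of this determinant assigns to the edges $e$ distinct triangles $F_e\supset e$. The intervals $[e,F_e]$, together with $[F,F]$ for each unassigned triangle $F$, complete the partitioning.
\end{proof}

Extracting a matching from a boundary map, as in the last paragraph, is an idea that goes back at least to Stanley \cite{St93}.

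\begin{cor}\label{cor:two}
Let $\Delta$ and $\Gamma$ be as in \eqref{eq:ddl}. Then the $2$-skeleton of $\Gamma$ is partitionable. If $\dim\Delta\le2$, then $\Delta$ has a partitioning that includes all the intervals $[R_i,F_i]$.
\end{cor}

\begin{proof}
There is nothing to prove if $\Gamma$ has no vertices. Otherwise $\Gamma$ is CM of the same dimension as $\Delta$. Apply Theorem \ref{thm:low} to $\Gamma$ with $\ell=\min\{3,\dim\Gamma+1\}$.
\end{proof}

Recall that $\sdepth I/I'\ge\ell$ if the monomials of $I\setminus I'$ can be partitioned into sets, each consisting of a fixed monomial times all monomials in some set of at least $\ell$ variables.

\begin{cor}\label{cor:sdepth}
Let $I'\subsetneq I$ be squarefree monomial ideals of $k[x_1,\dots,x_n]$, where $I$ may be the whole ring. Then $\sdepth I/I'\ge\min\{3,\depth I/I'\}$.
\end{cor}

\begin{proof}
Write $I=I_\Sigma$ and $I'=I_\Delta$, and let $\ell$ be the minimum in the statement, which we may assume is positive. Partition the faces of $\Delta\setminus\Sigma$ of size at most $\ell$ by Theorem \ref{thm:low}, and give each larger face its own interval. The monomials whose support lies in $[R,F]$ are exactly the products of $\prod_{i\in R}x_i$ with the monomials in the variables indexed by $F$. Here $|F|\ge\ell$ in every case.
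\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:low} finds a partitioning in polynomial time. A triangle as in Lemma \ref{lem:trace} can be located by rank computations, and the last step is a bipartite matching. By contrast, deciding whether an arbitrary two-dimensional complex is partitionable is NP-complete \cite{Wo}.
\end{remark}

\section{Building Partitionings of Subdivisions}\label{sec4}

We now allow any dimension. We cut a subdivided complex into handles, as is classical in piecewise linear topology, and cancel in pairs the pieces that are not unions of intervals. Welschinger \cite{We} obtains tilings of second barycentric subdivisions in a related way from discrete Morse functions. Our pairing comes from linear algebra instead, in the spirit of \cite{St93}, and need not be acyclic.

For a poset $P$, let $\cO(P)$ be its order complex, whose faces are the chains of $P$. We say $P$ is CM of rank $d$ if $\cO(P)$ is CM of dimension $d-1$. The empty poset is CM of rank $0$. A CM poset is graded, and we give its minimal elements rank $1$. Let $P_r$ be the subposet of elements of rank at most $r$. If $z$ has rank $r$, then $P_{<z}$ and $P_{>z}$ are CM of ranks $r-1$ and $d-r$, because their order complexes are links in $\cO(P)$. We often omit the braces around singletons in unions.

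\begin{defn}
Suppose all maximal chains of $P$ have $d$ elements, and let $Z(P)=\rH_{d-1}(\cO(P))$ be the space of top-dimensional cycles. A \textbf{cotree} of $P$ is a set $J$ of maximal chains such that the coordinate projection $Z(P)\to k^J$ is an isomorphism.
\end{defn}

Cotrees exist by linear algebra. The only cotree of the empty poset is $\{\varnothing\}$. In rank $1$, the cotrees are the sets consisting of all maximal chains but one.

\begin{lemma}\label{lem:cotree}
Let $P$ be CM of rank $d$, let $1\le r\le d$, and let $J'$ and $J$ be cotrees of $P_{r-1}$ and $P_r$. For $z$ of rank $r$, put $J/z=\{g\setminus z : z\in g\in J\}$. Then there is a map $\mu$ from $J'$ to the elements of rank $r$ such that, for each $z$ of rank $r$, the sets $\mu^{-1}(z)$ and $J/z$ are disjoint and their union is a cotree of $P_{<z}$.
\end{lemma}

\begin{proof}
The group $H_i(\cO(P_s),\cO(P_{s-1}))$ is the direct sum of the groups $\rH_{i-1}(\cO(P_{<y}))$ over all $y$ of rank $s$. So it vanishes unless $i=s-1$. Using this for $s=r+1,\dots,d$ gives
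\begin{equation}\label{eq:trunc}
\rH_{r-2}(\cO(P_r))\cong\rH_{r-2}(\cO(P))=0.
\end{equation}

Let $z$ range over the elements of rank $r$. A linear combination of the facets of $\cO(P_r)$ has a unique expression $\sum_z z*u_z$, where $u_z$ is a linear combination of the facets of $\cO(P_{<z})$. Its boundary is $\sum_zu_z-\sum_zz*\partial u_z$. This formula and \eqref{eq:trunc} yield an exact sequence
\[
0\longrightarrow Z(P_r)\longrightarrow\bigoplus_zZ(P_{<z})\longrightarrow Z(P_{r-1})\longrightarrow0,
\]
in which the map to $Z(P_{r-1})$ is summation.

Let $K_z$ be the kernel of the projection $Z(P_{<z})\to k^{J/z}$. Since $J$ is a cotree, the direct sum of these projections restricts to an isomorphism on $Z(P_r)$. So each projection is onto, and $\bigoplus_zK_z$ is a complement of $Z(P_r)$. It follows that the composite
\[
\bigoplus_zK_z\longrightarrow Z(P_{r-1})\longrightarrow k^{J'}
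\]
is an isomorphism. Take the Laplace expansion of its determinant along the blocks of columns given by the $K_z$. A nonzero term gives a partition $J'=\bigsqcup_zA_z$ such that each projection $K_z\to k^{A_z}$ is an isomorphism.

Every member of $A_z$ occurs in some cycle in $K_z$. Hence it is a maximal chain of $P_{<z}$, and it does not lie in $J/z$. The projection $Z(P_{<z})\to k^{A_z}\oplus k^{J/z}$ is an isomorphism, because its second component is onto with kernel $K_z$. Define $\mu$ to be $z$ on $A_z$.
\end{proof}

Put $\cS(P)=\sd\cO(P)$. Its faces are the flags of nonempty chains of $P$. Let $\cC(P)$ be the complex of all flags of chains, the empty chain being allowed as a member. We write $o$ for the empty chain when it plays the role of a vertex. Thus $\cC(P)$ is the cone over $\cS(P)$ with apex $o$.

For a minimal element $a$, let $\St_P(a)\subseteq\cS(P)$ consist of the flags all of whose members contain $a$, including the empty flag. Deleting $a$ from every member gives an isomorphism
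\begin{equation}\label{eq:star}
\St_P(a)\cong\cC(P_{>a}).
\end{equation}
For a chain $g=\{x_1<\dots<x_r\}$, define the flag
\[
\varphi(g)=\bigl\{\{x_r\},\{x_{r-1},x_r\},\dots,\{x_1,\dots,x_r\}\bigr\},
\]
and let $\varphi(\varnothing)$ be the empty flag. If $w$ lies above every element of a chain $h$, then
\begin{equation}\label{eq:phi}
\varphi(h\cup w)=\{c\cup w : c\in\varphi(h)\cup\{o\}\}.
\end{equation}

\begin{theorem}\label{thm:poset}
Let $P$ be CM of rank $d\ge1$. Let $J$ be a cotree of $P$, and let $a$ be a minimal element with $\{a\}\notin J$. Then $\cS(P)$ is the disjoint union of $\St_P(a)$, the singletons $\{\varphi(g)\}$ for $g\in J$, and proper $d$-intervals. Moreover, $\cS(P)$ is partitionable.
\end{theorem}

\begin{proof}
The condition $\{a\}\notin J$ is automatic for $d\ge2$. In every rank, each $J$ admits a suitable $a$, and each $a$ admits a suitable $J$.

We first note three consequences of the decomposition. Suppose it is known in all ranks from $1$ to $e$, where $e\ge0$, and let $Q$ be CM of rank $e$.
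\begin{enumerate}
\item[(A)] For every cotree $H$ of $Q$, the complex $\cS(Q)$ is the disjoint union of the singletons $\{\varphi(h)\}$ for $h\in H$, and $e$-intervals $[R,F]$ with $R\ne F$.
\item[(B)] $\cC(Q)$ is a disjoint union of $(e+1)$-intervals $[R,F]$ with $R\ne F$.
\item[(C)] If $z$ is a minimal element of $Q$, then $\cC(Q)\setminus\St_Q(z)$ is a disjoint union of proper $(e+1)$-intervals.
\end{enumerate}
The singletons in (A) are themselves $e$-intervals. So (A) implies (B), by replacing each $[R,F]$ with $[R,F\cup\{o\}]$. Statement (A) is trivial for $e=0$. For $e\ge1$ it follows from the decomposition, from \eqref{eq:star}, and from (B) in rank $e-1$.

For (C), the decomposition splits $\cS(Q)\setminus\St_Q(z)$ into $e$-intervals $[R,F]$ with $R\ne\varnothing$. Replace each of them with $[R,F\cup\{o\}]$. By \eqref{eq:star} and (B), the complex $\St_Q(z)$ splits into $e$-intervals $[R,F]$ with $R\ne F$. Replace each of these with $[R\cup\{o\},F\cup\{o\}]$. All the new intervals are proper, and they partition $\cC(Q)\setminus\St_Q(z)$.

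By (A), the last assertion of the theorem follows from the decomposition. We prove the decomposition by induction on $d$, so (A), (B) and (C) are available in ranks less than $d$.

\smallskip
\emph{Step 1: Handles.} Let $z\in P$ have rank $r$. If all members of a flag $f\in\cS(P)$ contain $z$, put
\[
f_{<z}=\{c\cap P_{<z} : c\in f\},\qquad f_{>z}=\{c\cap P_{>z} : c\in f\}.
\]
For $\mathcal A\subseteq\cC(P_{<z})$ and $\mathcal B\subseteq\cC(P_{>z})$, let $\mathcal A\times_z\mathcal B$ be the family of nonempty flags $f$ of this kind with $f_{<z}\in\mathcal A$ and $f_{>z}\in\mathcal B$. This operation distributes over disjoint unions in each argument.

Under inclusion, the chains of $P$ containing $z$ form the product of the poset of chains of $P_{<z}$ and the poset of chains of $P_{>z}$. The flags $f_{<z}$ and $f_{>z}$ are the two projections of $f$. So Corollary \ref{cor:product}(2) gives the following.
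\begin{enumerate}
\item[(D)] If $\mathcal A$ is an $r$-interval, $\mathcal B$ is a $(d-r+1)$-interval, and at least one of them is proper, then $\mathcal A\times_z\mathcal B$ is a disjoint union of proper $d$-intervals.
\end{enumerate}

Let $\cC^\circ(P_{<z})$ consist of the faces of $\cC(P_{<z})$ that contain $o$. A nonempty flag lies in $\cC^\circ(P_{<z})\times_z\cC(P_{>z})$ exactly when $z$ is the least element of its smallest member. Hence
\begin{equation}\label{eq:handles}
\cS(P)\setminus\{\varnothing\}=\bigsqcup_{z\in P}\cC^\circ(P_{<z})\times_z\cC(P_{>z}).
\end{equation}

\smallskip
\emph{Step 2: Splitting the handles.} Choose a cotree $J_r$ of $P_r$ for each $0\le r\le d$, where $J_0=\{\varnothing\}$, the cotree $J_1$ omits $\{a\}$, and $J_d=J$. When $d=1$, these requirements agree by the hypothesis on $a$. Applying Lemma \ref{lem:cotree} for each $r$ gives a map $\mu\colon J_0\cup\dots\cup J_{d-1}\to P$. For $z$ of rank $r$ it also gives the cotree
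\[
H_z=\mu^{-1}(z)\sqcup(J_r/z)
\]
of $P_{<z}$. We have $\mu(\varnothing)=a$, because $\varnothing\in J_1/z$ for every other minimal element $z$.

Apply (A) to $P_{<z}$ and $H_z$, and add $o$ to every face. This splits $\cC^\circ(P_{<z})$ into proper $r$-intervals and the singletons $\{\varphi(h)\cup\{o\}\}$ for $h\in H_z$. By (B) and (D), the contribution of each proper interval to \eqref{eq:handles} is a disjoint union of proper $d$-intervals. What remains of $\cS(P)$ is the empty flag and the disjoint families
\[
D(h\cup z)=\{\varphi(h)\cup\{o\}\}\times_z\cC(P_{>z})\qquad(z\in P,\ h\in H_z).
\]
By the definition of $H_z$, the chains $h\cup z$ that index these families are the following, each occurring once:
\begin{itemize}
\item the chain $\{a\}=\varnothing\cup\mu(\varnothing)$;
\item the chains $g\in J_d$;
\item the chains $g$ and $g\cup\mu(g)$, for $g\in J_r$ and $1\le r<d$.
\end{itemize}
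The family $D(\{a\})$ and the empty flag together form $\St_P(a)$. For $g\in J_d$ we have $D(g)=\{\varphi(g)\}$ by \eqref{eq:phi}. It remains to treat the pairs in the third item.

\smallskip
\emph{Step 3: Cancellation.} Let $g\in J_r$ with $1\le r<d$. Write $g=h\cup w$, where $w$ is the largest element of $g$ and $h=g\setminus w$. Put $z=\mu(g)$, $Q=P_{>w}$ and $\mathcal T=\{\varphi(h)\cup\{o\}\}$. Since $g$ is a maximal chain of $P_{<z}$, the element $z$ is minimal in $Q$. We claim that
\begin{equation}\label{eq:transfer}
\mathcal T\times_w\St_Q(z)=\{\varphi(g)\}\times_z\cC(P_{>z}).
\end{equation}
On either side, all members of a flag contain both $w$ and $z$. For any such flag $f$ we have $f_{<z}=\{c\cup w : c\in f_{<w}\}$, because $z$ covers $w$. By \eqref{eq:phi}, the condition $f_{<w}=\varphi(h)\cup\{o\}$ is then equivalent to $f_{<z}=\varphi(g)$. This proves \eqref{eq:transfer}.

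Now $D(g)=\mathcal T\times_w\cC(Q)$. Moving the part \eqref{eq:transfer} from $D(g)$ over to $D(g\cup z)$, we find that $D(g)\sqcup D(g\cup z)$ is the disjoint union of
\[
\mathcal T\times_w\bigl(\cC(Q)\setminus\St_Q(z)\bigr)
\qquad\text{and}\qquad
[\varphi(g),\varphi(g)\cup\{o\}]\times_z\cC(P_{>z}).
\]
The first family is a disjoint union of proper $d$-intervals by (C) and (D), since $\mathcal T$ is an $r$-interval. So is the second, by (B) and (D), since $[\varphi(g),\varphi(g)\cup\{o\}]$ is a proper $(r+1)$-interval and $z$ has rank $r+1$.
\end{proof}

\begin{cor}\label{cor:sd2}
The second barycentric subdivision of every CM complex is partitionable. If $\Delta$ has dimension $d-1$ and is decomposed as in \eqref{eq:ddl}, then each term on the right side of
\[
\sd^2\Delta=\sd^2\Gamma\sqcup\sd^2[R_1,F_1]\sqcup\dots\sqcup\sd^2[R_m,F_m]
\]
is $d$-partitionable.
\end{cor}

\begin{proof}
Let $P$ be the poset of nonempty faces of a CM complex $\Lambda$, which we may assume has a vertex. Then $\cO(P)=\sd\Lambda$ is CM, so $\sd^2\Lambda=\cS(P)$ is partitionable by Theorem \ref{thm:poset}. This applies in particular to $\Gamma$. For the remaining terms, use Corollary \ref{cor:product}(1) twice.
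\end{proof}

Corollaries \ref{cor:two} and \ref{cor:sd2}, applied to the decomposition \eqref{eq:ddl} of \cite{DDL}, prove Theorem \ref{t1}.

\section{Examples}\label{sec5}

We first illustrate Section \ref{sec3} on the six-vertex projective plane, which is minimal CM over $\QQ$. Its facets are
\[
123,\ 134,\ 145,\ 156,\ 126,\ 235,\ 245,\ 246,\ 346,\ 356.
\]
The intervals $[\varnothing,123]$, $[4,134]$, $[5,145]$ and $[6,156]$ cover the vertices. Six edges and six triangles remain, and the boundary matrix between them has determinant $\pm2$. One of its two nonzero terms gives
\[
[26,126],\ [25,235],\ [35,356],\ [36,346],\ [46,246],\ [24,245].
\]

The next two families show the limits of Theorem \ref{t1}.

\begin{itemize}
\item \emph{Shelling moves do not suffice.} Take a triangulated dunce hat, or an iterated suspension of one. It is CM and acyclic, and each ridge lies in at least two facets. These properties pass to barycentric subdivisions, and they imply minimality by \cite[Theorem 1.2(2)]{DDL}. So in each dimension at least two there is a complex $\Delta$ such that $\sd^j\Delta$ is minimal CM for all $j\ge0$. For these complexes \eqref{eq:ddl} contains no intervals at all, whereas Theorem \ref{t1} partitions $\sd^j\Delta$ completely for every $j\ge2$.

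\item \emph{Some subdivision is needed above dimension two.} The complex $C_3$ of \cite{DGKM} is three-dimensional, CM and not partitionable, and it is minimal CM by \cite[Section 5]{DDL}. It has depth $4$ and Stanley depth $3$, so the constant $3$ in Theorem \ref{thm:low} and Corollary \ref{cor:sdepth} is optimal. Iterated cones over $C_3$ are also CM and not partitionable. Hence all CM complexes of dimension $n$ are partitionable if and only if $n\le2$. For each $n\ge3$, the least number of barycentric subdivisions that makes all of them partitionable is one or two.
\end{itemize}

Finally, \cite[Section 4]{DGKM} asks whether every simplicial ball is partitionable. By Corollary \ref{cor:sd2}, every triangulated ball or sphere becomes partitionable after two barycentric subdivisions, whether or not the triangulation is piecewise linear.

\end{document}
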